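# Modified Novikov–Veselov deformations of tori of finite Willmore energy

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper treats the Cauchy problem for soliton deformations of tori in three-dimensional space. The initial torus is only assumed to lie in the natural domain of the Willmore functional $W=\int H^2d\mu$.

Konopelchenko [Kon] observed that Bogdanov's modified Novikov–Veselov (mNV) equation [Bg] deforms surfaces given by the generalized Weierstrass formulas. Taimanov [T1, Theorems 1 and 2] proved that a smooth doubly periodic solution carries tori to tori and preserves the conformal class and $W$, and he stated short-time existence for analytic tori. The deformation of smooth tori is Möbius invariant [BPP] and preserves a spectral curve which determines $W$ (see [GS, T2]).

The variational theory of $W$ uses a much larger class [KL]. By a *torus* we mean a lattice $\Gamma\subset\mathbb C$ together with a conformal map $F\in W^{2,2}(\mathbb C/\Gamma,\mathbb R^3)$ for which $\log|F_x|$ is bounded. Such a map need not be $C^1$. Its potential $U$ lies only in $L^2$, the scaling-critical space of the mNV equation, where the nonlinear terms of the equation have no evident meaning.

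On the plane, Nachman, Perry and Tataru [NPT] proved well-posedness in $L^2$ for the defocusing equation, extending Schottdorf's theorem for small data. These proofs use a dispersive gain of derivatives which is absent on a torus (cf. [AG]). Moreover, the geometric equation is focusing and has solutions which blow up [T3].

We prove the following.

*The mNV deformation extends uniquely to a continuous local flow on the space of all $W^{2,2}$ tori, and this flow preserves the conformal class and the Willmore functional (Theorem 1). If $W<12\pi$, the flow exists in $S^3=\mathbb R^3\cup\infty$ for all time, and its orbits are precompact modulo Möbius transformations. For any value of $W$, it can stop only by concentrating at least $4\pi$ of the energy $(H^2-K)d\mu$ (Theorem 2).*

The proof approximates the flow by iterated Darboux transformations, which commute with it and are continuous in $W^{2,2}$. This is a discrete form of the method of commuting flows of Killip and Vişan [KV]. The Darboux transformations of tori are those of [BLPP], and generating a hierarchy by such steps goes back to Miwa [M]. Spectral curves, Darboux transformations and weak limits for $L^2$ potentials were studied by Schmidt [S1, S2] and by Ogilvie and Schmidt [OS]. Section 5 uses Schmidt's idea of controlling concentration by a Darboux transformation. The main new steps are Propositions 9 and 10, which compare the two evolutions using only $L^2$ bounds on the curvature.

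## 2. Modified Novikov–Veselov equation

### 2.1. The equation and its smooth solutions

Write $\mathbb H=\mathbb C\oplus\mathbb Cj$. In the operators $\partial,\bar\partial$ the unit $i$ acts from the left, so that $\partial j=j\bar\partial$. For a complex periodic potential $u$ put
$$D_u=\bar\partial-uj .$$
A *Floquet function* is a nonzero solution of $D_u\Phi=0$ of the form $\Phi=m\,e^{kz+a\bar z}$ with periodic $m\in L^4$. Let $\Sigma(u)$ be the set of exponents $(k,a)$ which occur. Multiplying $u$ by a unimodular constant does not change this set. We say that $u'$ *inherits the spectrum* of $u$ if $\Sigma(u)\setminus\Sigma(u')$ is at most countable. This relation is transitive.

Let $u$ be smooth, and let $\Psi$ be a formal solution of $D_u\Psi=0$, that is, a Taylor series at a point. The values of $\Psi_l=\partial^l\Psi$ at the point are arbitrary. They determine all other derivatives by the rules
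$$\bar\partial\Psi_l=\partial^l(uj\Psi),\qquad \partial(cj\Psi)=c_zj\Psi-c\bar u\Psi,\qquad \bar\partial(cj\Psi_l)=c_{\bar z}j\Psi_l+cj\Psi_{l+1},\tag{2.1}$$
where $c$ is any complex function.

A *motion* is a smooth family $u(t)$ together with an operator
$$A=\partial^3+uj\partial^2+q_1\partial+q_0$$
with smooth periodic quaternionic coefficients, such that $D_uA\Psi=u_tj\Psi$ for all formal solutions. Equivalently,
$$(D_u)_t+D_uA=A'D_u\tag{2.2}$$
for some differential operator $A'$. The coefficient of $j\Psi_2$ in this condition shows that the $j$-part of $q_1$ is $-u_{\bar z}j$.

For real $u=U$ take
$$A=\partial^3+Uj\partial^2+(3V-U_{\bar z}j)\partial+\tfrac32V_z+(U_{\bar z\bar z}+3U\bar V)j,\qquad V_{\bar z}=(U^2)_z,\quad \int V=0.\tag{2.3}$$
By (2.1), this is a motion exactly when $U$ solves the mNV equation
$$U_t=2\operatorname{Re}\left(U_{zzz}+3VU_z+\tfrac32V_zU\right).\tag{2.4}$$

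**Proposition 1.** *1) For smooth periodic initial data, (2.4) has a smooth solution, which can be continued as long as its $H^3$ norm is bounded.*

*2) In any motion, a Floquet function given at one time extends to a smooth family of Floquet functions with the same exponents and with $\Phi_t=A\Phi$.*

*Proof of Proposition 1.* 1) The equation has the form
$$U_t=(\partial^3+\bar\partial^3)U+3(V\partial+\bar V\bar\partial)U+\tfrac32UL(U^2),$$
where $L$ is a real skew-adjoint Fourier multiplier of order one. Let $Y$ be a derivative of $U$ of order $s\ge3$. In the equation for $Y$, the nonlinear terms with $s+1$ derivatives on one factor are a transport term and $3UL(UY)$. The latter is orthogonal to $Y$. Integration by parts and the Moser inequalities give
$$\frac d{dt}\|U\|_{H^s}^2\le C_s\|U\|_{H^3}^2\|U\|_{H^s}^2 .$$
The same estimate holds for Galerkin approximations, and the assertion follows.

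2) Consider the elliptic operator $D=D_{u(t)}$ on functions with the given exponents. At a time $t_0$, let $\Pi$ be a projection onto its kernel $N$, and let $N'$ be a complement of its image consisting of smooth functions. For $t$ near $t_0$ the map $(\varphi,\nu)\mapsto(D\varphi+\nu,\Pi\varphi)$, $\nu\in N'$, is invertible. Its inverse supplies smooth families of operators $E$, $E'$ and $Z:N\to N'$ with
$$DE=Z,\qquad \Pi E=1,\qquad E'D=Z\Pi,\qquad E'|_{N'}=1 .$$
By (2.2), $Z_t=A'Z+D(E_t-AE)$. Applying $E'$ gives $Z_t=E'A'Z-Z\Pi AE$. Since $Z(t_0)=0$, we obtain $Z\equiv0$. Hence the kernels $E(t)N$ form a smooth vector bundle, and $\partial_t-A$ is a connection on it. Parallel transport gives the required family. ∎

### 2.2. Darboux transformations

Call a solution $\Phi\in H^1_{loc}$ of $D_u\Phi=0$ *regular* if $\log|\Phi|$ is locally bounded. Then
$$\alpha=d\Phi\,\Phi^{-1}=dz(\beta+vj)+d\bar z\,uj,\qquad \beta=\partial\log|\Phi|^2 ,$$
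with complex $\beta,v\in L^2_{loc}$. The identity $d\alpha=\alpha\wedge\alpha$ reads
$$\tfrac12\Delta\log|\Phi|=|v|^2-|u|^2,\qquad v_{\bar z}-u_z+\beta u+\bar\beta v=0.\tag{2.5}$$
For another solution $\Psi$ we have
$$d(\Phi^{-1}\Psi)=\Phi^{-1}dz\,\Psi',\qquad \Psi'=(\partial-\beta-vj)\Psi.\tag{2.6}$$
This form is closed, which means that $D_{-v}\Psi'=0$.

**Proposition 2.** *Let $\Phi$ be a smooth Floquet function without zeros. Then $-v$ inherits the spectrum of $u$. If $u(t)$ is a motion and $\Phi_t=A\Phi$, then $-v(t)$ is a motion, with an operator $\tilde A$ such that $\Psi_t=A\Psi$ implies $\Psi'_t=\tilde A\Psi'$.*

*Proof of Proposition 2.* The map $\Psi\mapsto\Psi'$ preserves exponents. Its kernel $\Phi\mathbb H$ contains Floquet functions for only countably many exponents. This proves the first claim.

If $\Psi_t=A\Psi$, the rules (2.1) give
$$\Psi'_t=\Psi_4-(\beta+vj)\Psi_3+\dots=(\partial^3-vj\partial^2+\tilde q_1\partial+\tilde q_0)\Psi'+q\Psi .$$
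The choice $\Psi=\Phi$ shows that $q=0$. The equation $D_{-v}\Psi'=0$ is preserved to first order in $t$, and each of its formal solutions has the form $\Psi'$. So the operator in parentheses defines a motion. ∎

### 2.3. Floquet functions of square integrable potentials

All tori $\mathbb C/\Gamma$ are identified with $\mathbb R^2/\mathbb Z^2$ by a basis of $\Gamma$. The basis may vary along a convergent sequence, and all constants are locally uniform in it. We write $\langle\cdot\rangle$ for the mean and $\|u\|^2=\langle|u|^2\rangle$.

Let $e_\nu$, $\nu\in\mathbb Z^2$, be the characters, with $\partial e_\nu=\xi_\nu e_\nu$. Let $u_{>r}$ be the part of $u$ with $|\nu|=\max|\nu_i|>r$. For integer $r$, let $C_r$ be the positively oriented parallelogram $\{\xi_\nu:\nu\in\mathbb R^2,\ |\nu|=r+\frac12\}$.

Fix $\rho>0$ smaller than $\frac1{10}\min_{\nu\ne0}|\xi_\nu|$ and smaller than the distance from these contours to the lattice $\{\xi_\nu\}$. Call $k$ *admissible* if $|k-\xi_\nu|>\rho$ for all $\nu$. Put
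$$\mathcal B(M,K,\delta)=\{u:\ \|u\|\le M,\ \|u_{>K}\|\le\delta\}.$$

**Proposition 3.** *Given $M$ and $0<\eta<1$, there is $\delta>0$ such that for every $K$ the following holds, uniformly in $u\in\mathcal B(M,K,\delta)$, for large admissible $k$ and large integers $R$.*

*1) There is exactly one $a=a(k;u)$ with $|a|\le\rho$ and $(k,a)\in\Sigma(u)$, and it is holomorphic in $k$. The Floquet function is unique up to a complex right factor. It can be normalized by $m=m_1+jm_2$, $\langle m_1\rangle=1$.*

*2) For fixed $k$, the number $a$ and the function $m\in L^2$ are continuous with respect to weak convergence of $u$. If $u_n$ converges strongly and $k_n\to\infty$, then $a\to0$ and $m\to1$ in $L^2$.*

*3) We have*
$$\frac1R\sum_{R\le r<2R}\left|\frac1{2\pi i}\oint_{C_r}a\,dk+\|u\|^2-\|u_{>r}\|^2\right|\le\sum_{d\ge2}\eta^d\,\|u_{>R/2d}\|^2.\tag{2.7}$$

*Proof of Proposition 3.* The equation for $m$ is
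$$(\bar\partial+a)m_1=-um_2,\qquad(\partial+k)m_2=\bar um_1 .$$
Put $G=(\partial+k)^{-1}$ and $E=uG\bar u$. For $|b|\le\rho$, let $H_b$ invert $\bar\partial+b$ on functions of zero mean and annihilate constants. The system becomes
$$(1+H_aE)m_1=\langle m_1\rangle,\qquad a\langle m_1\rangle=-\langle Em_1\rangle .$$
Solutions in $L^4$ belong to $W^{1,4/3}\subset H^{1/2}$.

Let $J=(1-\Delta)^{1/4}$ and $Y_k(u)=|\partial+k|^{-1/2}\bar uJ^{-1}$. Conjugation by a character reduces $k$ to a bounded set. Hence the embedding $H^{1/2}\subset L^4$ gives $\|Y_k(u)\|\le C\|u\|$ for the operator norm on $L^2$. For a single character, $\|Y_k(e_\nu)\|\to0$ as $k\to\infty$. Therefore $\|Y_k(u)\|\le\varkappa:=C\delta$ on $\mathcal B$ for large $k$.

Now $E=JY_k^*\Theta Y_kJ$ with unitary $\Theta$, and $JH_bJ$ is bounded. For small $\delta$ the Neumann series for $(1+H_aE)^{-1}$ converges in $H^{1/2}$. The problem reduces to $a=f(a,k)$, where
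$$f(b,k)=\sum_{l\ge1}f_l,\qquad f_l=(-1)^l\langle E(H_bE)^{l-1}1\rangle,\qquad |f_l|\le(C\varkappa^2)^l .$$
Rouché's theorem proves 1), and the argument principle gives
$$a=\sum_{p\ge1}\frac1{2\pi ip}\oint_{|b|=\rho}\Big(\frac{f(b,k)}b\Big)^p\,db.\tag{2.8}$$

For fixed $k$ the functions $m$ are bounded in $W^{1,4/3}$, hence precompact in $L^2$. We may therefore pass to a weak limit of $u$ in the equation, and uniqueness gives the first part of 2). In the second part $\|Y_{k_n}(u_n)\|\to0$, and the claim follows from the series.

We turn to 3). The quadratic part of (2.8) is $f_1=-\sum|\hat u_\nu|^2/(k-\xi_\nu)$. Its integral cancels the other two terms on the left of (2.7). The part of degree $2d\ge4$ is a combination of products $f_{l_1}\cdots f_{l_p}$ with $\sum l_i=d$, of total weight at most $C^d$. For $d=2$ only $f_2$ occurs, because $f_1$ does not depend on $b$.

In such a product, split each of the $2d$ factors $u$ into the high part $u_{>R/2d}$ and the remaining low part. Suppose that at most one factor is high. The frequencies in each $f_l$ sum to zero, so every $G$ acts at a frequency $|\nu|\le R$. The product is then a rational function of $k$ with all poles inside $C_r$, and it is $O(k^{-d})$. Its integral vanishes.

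Group the other terms according to the positions of the first two high factors, and call these two factors marked. There are at most $4d^2$ groups. In each group an unmarked factor is either $u$ or its low part, so it lies in $\mathcal B$.

The two outer factors of $f_{l_1}$ enter through
$$|g|_k^2=\|Y_k(g)1\|^2=\sum_\nu\frac{|\hat g_\nu|^2}{|k-\xi_\nu|}.$$
Comparison with an area integral gives
$$\frac1R\sum_{R\le r<2R}\oint_{C_r}|g|_k^2\,|dk|\le C\|g\|^2.\tag{2.9}$$
Every other factor $g$ contributes $C\|Y_k(g)\|$. So the averaged integral of a group is at most
$$C^d(1+M)^2\varkappa^s\|u_{>R/2d}\|^2,$$
where $s$ is the number of factors which are neither outer nor marked.

We have $s\ge d/2$, except when $d=2$ and both inner factors are marked. In that case Hölder's inequality bounds the term by
$$C\|u_{>R/4}\|^2\,\|(k-\partial)^{-1}g\|_{L^4}\,\|G\bar g'\|_{L^4},\qquad g,g'\in\mathcal B .$$
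The first $L^4$ norm is at most $C|g_{>K}|_k+C_{K,M}/|k|$, and the second has the same bound with $g'$. By (2.9), the averaged integral is at most $C(\delta^2+o(1))\|u_{>R/4}\|^2$ as $R\to\infty$. A sufficiently small $\delta$ gives (2.7). ∎

From now on $\eta$ is fixed so that $3^{10}\sum_{d\ge2}\eta^d(2d)^{10}\le\frac12$. The symbol $\mathcal B$ denotes a class with the corresponding $\delta=\delta(M)$. Enlarging $K$, we can include in $\mathcal B$ any compact subset of the ball $\|u\|\le M$.

**Proposition 4.** *1) If $a(k;u')=a(k;u)$ for all large admissible $k$, then $\|u'\|=\|u\|$. This applies whenever $u'$ inherits the spectrum of $u$.*

*2) If $u_n\to u$ in $L^2$ and $u_n'\in\mathcal B$ inherits the spectrum of $u_n$, then a subsequence of $u_n'$ converges in $L^2$.*

*3) The smooth potentials in $\mathcal B$ which inherit the spectrum of a fixed smooth $u$ are bounded in $H^3$.*

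*Proof of Proposition 4.* The right side of (2.7) tends to zero as $R\to\infty$, so the function $a$ determines $\|u\|$. Countably many exceptional $k$ do not matter, by continuity. This proves 1).

In 2), any weak limit $u'$ satisfies $a(k;u')=a(k;u)$ by Proposition 3. Thus $\|u'\|=\|u\|=\lim\|u'_n\|$, and the convergence is strong.

For 3) put $N(u)=\sup_{r>0}r^{10}\|u_{>r}\|^2$, which is finite for smooth $u$. For large $r$, apply (2.7) to $u$ and to $u'$ with $R=\lfloor r/2\rfloor\ge r/3$. This gives
$$r^{10}\|u'_{>r}\|^2\le CN(u)+\tfrac12N(u').$$
For the remaining $r$ the left side is bounded in terms of $\mathcal B$. Hence $N(u')$ is bounded. ∎

## 3. Weierstrass representation

### 3.1. Convergence of solutions

We use two known facts.

First, at each zero $p$, a nonzero smooth solution of $D_u\Psi=0$ has the form $(z-p)^lc+O(|z-p|^{l+1})$ with $c\ne0$ [FLPP]. Hence (2.5) becomes
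$$\tfrac12\Delta\log|\Psi|=\mu-|u|^2,\qquad \mu=|v|^2+\pi\sum_p(\operatorname{ord}_p\Psi)\,\delta_p\ge0.\tag{3.1}$$

Second, let $N$ be a map from a disc to $S^2$ with sufficiently small Dirichlet energy $e$. Then the solution of $\Delta f=\operatorname{Jac}N$ with zero boundary values satisfies $|f|\le Ce$. This is Hélein's moving frame lemma combined with Wente's inequality [H, Lemma 5.1.4 and Theorem 3.1.2].

**Proposition 5.** *Let $\Psi_n$ be smooth solutions with smooth potentials $u_n$, and let $|u_n|^2$ converge in $L^1_{loc}$. Suppose that $\Psi_n$ converges in $L^2_{loc}$ to a regular solution $\Psi$ with potential $u$. Then on every compact set $\Psi_n$ eventually has no zeros and is bounded in $H^1$, and $\log|\Psi_n|\to\log|\Psi|$ uniformly. If $u_n\to u$ in $L^2_{loc}$, then $\Psi_n\to\Psi$ in $H^1_{loc}$.*

*Proof of Proposition 5.* Put $\ell_n=\log|\Psi_n|$. By (3.1), $\ell_n$ is locally the sum of a subharmonic function and a term which converges in $L^1$. Its positive part is bounded in $L^1_{loc}$, and $\ell_n\to\ell=\log|\Psi|$ in measure. Compactness of subharmonic functions gives $\ell_n\to\ell$ in $L^1_{loc}$. Therefore
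$$\mu_n\to\tfrac12\Delta\ell+\lim|u_n|^2 .$$
This measure is absolutely continuous by (2.5). So, for any $\delta>0$, each point has a disc on which $\mu_n+|u_n|^2$ eventually has mass less than $\delta$. For $\delta<\pi$ this excludes zeros.

The map $N_n=\Psi_n^{-1}i\Psi_n$ satisfies
$$|\nabla N_n|^2=8(|u_n|^2+|v_n|^2),\qquad \operatorname{Jac}N_n=\pm4(|v_n|^2-|u_n|^2).$$
On the disc, $\ell_n$ is thus within $C\delta$ of a harmonic function bounded in $L^1$. As $\delta$ is arbitrary, $\ell_n\to\ell$ locally uniformly. For a cutoff function $\chi$, the identity
$$\int\chi|\nabla\ell_n|^2=\tfrac12\int\ell_n^2\Delta\chi-\int\chi\,\ell_n\Delta\ell_n\tag{3.2}$$
gives the $H^1$ bound.

If $u_n\to u$, then $v_n\rightharpoonup v$ and $\int\chi|v_n|^2\to\int\chi|v|^2$, so $v_n\to v$ strongly. Applying (3.2) to $\ell_n-\ell$ gives $\beta_n\to\beta$. ∎

### 3.2. Framed tori

Darboux transformations take tori out of $\mathbb R^3=\operatorname{Im}\mathbb H$, so we work in $\mathbb H$. A *framed torus* $\mathbf x=(F,\Psi,\Lambda)$ consists of a periodic map $F:\mathbb C\to\mathbb H$ and two regular solutions such that
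$$dF=\Psi^{-1}dz\,\Lambda .$$
We require that $\Psi$ and $\Lambda$ be multiplied by the same signs $\pm1$ under $\Gamma$. Then $\Psi F$ solves the same equation as $\Psi$, and by (2.6)
$$\alpha=d\Psi\,\Psi^{-1}=dz(\beta+vj)+d\bar z\,uj,\qquad \alpha'=d\Lambda\,\Lambda^{-1}=dz(\beta'+wj)-d\bar z\,vj .$$

The map $F$ determines its frame up to a constant left factor in $\mathbb C^*$. Indeed, for another frame $(P\Psi,Q\Lambda)$ we have $P\,dz=dz\,Q$. So $P=Q$ is complex. It is holomorphic by the Dirac equations, and it is bounded.

To measure distances, normalize $\|\Psi\|=1$. Then add the distance between the lattice bases, the $H^1$ distances for $\Psi$ and $\Lambda$, and the uniform distances for $F$, $\log|\Psi|$ and $\log|\Lambda|$. Two framed tori are *equivalent* if they differ by a translation of $z$ and a constant factor in the frame. After normalization these operations form a compact group of isometries, so the quotient is a metric space.

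For a torus in $\mathbb R^3$, lift the Sobolev frame of its tangent planes to $S^3$. This gives the Weierstrass formulas of [T1] in the form
$$dF=\bar\lambda\,ij\,dz\,\lambda,\qquad D_U\lambda=0,\qquad\lambda=\psi_2+j\psi_1,$$
where the Dirac equation with real $U$ expresses that $dF$ is closed. Thus $F$ has the frame $\Psi=(\bar\lambda ij)^{-1}$, $\Lambda=\lambda$, for which
$$v=-U,\quad u=-\bar w,\quad\beta=-\beta',\qquad H^2d\mu=4U^2dx\,dy,\quad(H^2-K)d\mu=4|w|^2dx\,dy .$$
Convergence of such tori means convergence of $F$ in $W^{2,2}$ and uniform convergence of $\log|F_x|$.

Möbius transformations are assumed to preserve orientation. They replace $\Psi$ and $\Psi F$ by linear combinations with constant right coefficients. Hence they preserve $u$.

A *motion of framed tori* is a smooth family for which $u(t)$ is a motion and both $\Psi$ and $\Psi F$ evolve by its operator $A$. This notion is Möbius invariant.

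**Proposition 6.** *1) Smooth tori are dense among the tori in $\mathbb R^3$.*

*2) Every smooth torus in $\mathbb R^3$ has an mNV deformation, which lasts as long as $U$ is bounded in $H^3$ and $\lambda$ has no zeros. It is a motion of framed tori.*

*Proof of Proposition 6.* 1) Since $\nabla F\in H^1$, its mean oscillation on small discs tends to zero uniformly. The differentials of the mollifications of $F$ are therefore uniformly close to conformal matrices whose norms are bounded above and below. So the mollifications are immersions. Their Beltrami coefficients tend to zero uniformly, and their areas and Willmore energies converge.

Reparametrize them conformally by normalized quasiconformal maps. We get smooth tori $F_n$ with $\Gamma_n\to\Gamma$ and $F_n\to F$ uniformly. Convergence of areas gives convergence in $H^1$. The spinors are bounded in $L^4$, and then in $W^{1,4/3}$ by the Dirac equation. So $\pm\lambda_n\to\lambda$ in $L^2$ and $U_n\rightharpoonup U$. Convergence of $W$ makes the last limit strong, and Proposition 5 applies.

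2) Proposition 1 gives $U(t)$ and $\lambda(t)$. Define an operator $\mathcal C$ by
$$\bar\lambda ij\,\mathcal C\mu=\bar\lambda ij\,\partial^2\mu-\overline{\partial\lambda}\,ij\,\partial\mu+\overline{\partial^2\lambda}\,ij\,\mu+3\bar\lambda ij\,V\mu .$$
If $\mu$ is a formal solution of $D_U\mu=0$ evolving by (2.3), then
$$(\bar\lambda ij\,dz\,\mu)_t=d(\bar\lambda ij\,\mathcal C\mu).\tag{3.3}$$
This is the polarized form of [T1, Proposition 7], and it follows by substituting (2.1) and (2.3). The mNV deformation is defined by $F_t=\bar\lambda ij\,\mathcal C\lambda$, which is periodic and imaginary.

For a formal solution $\Xi$ of $D_u\Xi=0$, put $\mu=(\partial-\beta-vj)\Xi$ and
$$\hat A\Xi=\Psi_t\Psi^{-1}\Xi+\mathcal C\mu .$$
By (3.3), the evolution $\Xi_t=\hat A\Xi$ preserves the relation $d(\Psi^{-1}\Xi)=\Psi^{-1}dz\,\mu$ to first order. Hence it preserves $D_u\Xi=0$. Since $\mathcal C=\partial^2+(\beta+uj)\partial+\dots$, we have $\hat A=\partial^3+uj\partial^2+\dots$. Both $\Psi$ and $\Psi F$ evolve by $\hat A$. ∎

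### 3.3. Integrals of two-forms

Fix a framed torus $\mathbf x$ with map $F$. There are $r,c>0$ such that the maps $F'$ of all framed tori near $\mathbf x$ satisfy
$$|F'(z)-F'(z')|\ge c|z-z'|\qquad\text{for }|z-z'|\le4r .$$
Indeed, $\int|\nabla^2F'|^2$ is uniformly small on small discs. By the Poincaré and Morrey inequalities, on each such disc $F'$ differs from a nondegenerate conformal affine map by a small multiple of the radius.

Let $\mathbf x'$ be near $\mathbf x$ up to equivalence, and let $\|F'-F\|_\infty<cr/4$. For a point $z_0$ and a smooth two-form $\omega$ supported in the ball of radius $cr/2$ about $F(z_0)$, put
$$I(\mathbf x')=\int_{|z-z_0|<2r}F'^*\omega .$$
The integrand vanishes for $r\le|z-z_0|\le 4r$. So $I$ does not change under small translations of $z$.

Define a complex function $g$ on the disc by
$$\operatorname{Re}(gs)=d\omega_{F'}(\Psi^{-1}sj\Lambda,F'_x,F'_y)\qquad(s\in\mathbb C),$$
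where the frame is that of $\mathbf x'$. Then $g\in H^1\cap L^\infty$ has compact support. Put
$$\dot I(\mathbf x')=\operatorname{Re}\int g\sigma\,dx\,dy,\qquad \sigma=w_z-u_{\bar z}+\theta w+\bar\theta u,\qquad\theta=\beta+\beta' .\tag{3.4}$$
Since $\sigma\in H^{-1}+L^1$, the functional $\dot I$ is well defined and continuous. For tori in $\mathbb R^3$ we have $\sigma=2\operatorname{Re}w_z$, the normal velocity used in [BPP].

**Proposition 7.** *1) Along a motion, $dI/dt=\dot I$.*

*2) If $\mathbf x'$ has the same lattice as $\mathbf x$ and $I(\mathbf x')=I(\mathbf x)$ for all $z_0$ and $\omega$, then $\mathbf x'$ is equivalent to $\mathbf x$.*

*Proof of Proposition 7.* 1) Let $q^c$ denote the complex part of a quaternion $q$. For any function $Y$ we have $\partial(YF)=(\partial Y)F+(Y\Psi^{-1})^c\Lambda$. Hence, for $l=1,2,3$, the coefficient of $j$ in
$$\big(\partial^l(\Psi F)-(\partial^l\Psi)F\big)\Lambda^{-1}$$
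is $0$, $w$ and $w_z+\theta w$ respectively. For $l=1,2$ the complex parts are $1$ and $\theta$. It follows that
$$\Psi F_t=A(\Psi F)-(A\Psi)F=(b+\sigma j)\Lambda$$
with complex $b$. The term with $b$ is tangential, and Stokes' formula gives the claim.

2) On the disc, $F$ and $F'$ are bi-Lipschitz embeddings which define the same current in the ball. So they have the same oriented image there. Thus $F'=F\circ\varphi$ near $z_0$, where $\varphi(z)$ is the unique preimage with $|\varphi(z)-z|<r/4$. These local maps agree. They are Lipschitz, conformal and orientation preserving, hence holomorphic. The bounded entire function $\varphi(z)-z$ is constant. Finally, the map determines the frame. ∎

## 4. Deformation of tori of finite energy

### 4.1. Discrete deformation

Let $\mathbf x$ be a smooth framed torus, $k=1/\varepsilon$ a large admissible number, and $\Phi$ the Floquet function of Proposition 3. Write $\partial\Phi=(\beta_\Phi+v_\Phi j)\Phi$. Apply the operator $-\varepsilon(\partial-\beta_\Phi-v_\Phi j)$ to $\Psi$ and $\Psi F$, and call the results $\tilde\Psi$ and $\tilde\Psi\tilde F$. They are solutions with potential $\tilde u=-(\varepsilon/\bar\varepsilon)v_\Phi$, and
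$$\tilde F=F-\tilde\Psi^{-1}\varepsilon\Lambda.\tag{4.1}$$
If $\Phi$, $\tilde\Psi$ and $\tilde\Lambda=\tilde\Psi\tilde F_x$ have no zeros, we obtain a smooth framed torus $T_k\mathbf x$. By Propositions 1–3, it inherits the spectrum of $\mathbf x$, and $T_k$ carries motions to motions wherever it is defined.

Put $\tilde\Psi=P\Psi$ and $\tilde\Lambda=Q\Lambda$. The definition of $\tilde\Psi$ and the differential of (4.1) give
$$\begin{aligned}P&=1-\varepsilon\beta+\varepsilon(\beta_\Phi-k)-(\varepsilon v+\bar\varepsilon\tilde u)j,\\ Q&=P^c+\varepsilon(\tilde\beta-\beta')-(\varepsilon w-\bar\varepsilon\tilde v)j .\end{aligned}\tag{4.2}$$
Below, $\alpha(\varepsilon)$ is the value of the form $\alpha$ on the vector $\varepsilon\in\mathbb C$.

**Proposition 8.** *1) Let smooth framed tori $\mathbf x_n$ converge to $\mathbf x$, and let $k_n\to\infty$ be admissible. Then $T_{k_n}\mathbf x_n$ is defined for large $n$ and converges to $\mathbf x$. Moreover, in $L^2$,*
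$$P=1-\alpha(\varepsilon)+o(\varepsilon),\qquad Q=1-\alpha'(\varepsilon)+o(\varepsilon).\tag{4.3}$$

*2) There is a neighbourhood of $\mathbf x$ in which, for each sufficiently large admissible $k$, the map $T_k$ is defined on smooth framed tori and carries convergent sequences to convergent sequences.*

*Proof of Proposition 8.* 1) The function $e^{-k_nz}\Phi_n$ solves a Dirac equation whose potential has modulus $|u_n|$. By Proposition 3 it tends to $1$ in $L^2_{loc}$. By Proposition 5, $\Phi_n$ has no zeros and $\log|m|\to0$ uniformly. Integration of (2.5) gives $\|\tilde u_n\|=\|u_n\|$. Then (3.2) gives
$$\beta_\Phi-k=\bar a+\partial\log|m|^2\to0\quad\text{in }L^2 .$$

By (4.2), $\tilde\Psi_n\to\Psi$ in $L^2$. The Dirac equation shows that $\tilde u_n\rightharpoonup u$, and equality of norms makes this convergence strong. Proposition 5 now applies to $\tilde\Psi_n$ and gives $\tilde\beta_n\to\beta$ and $\tilde v_n\to v$. By (4.2) it then applies to $\tilde\Lambda_n$. Formulas (4.1) and (4.2) give the remaining assertions.

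2) By 1) and its proof, there is a neighbourhood in which, for all large $k$, the functions $m,\tilde\Psi,\tilde\Lambda$ have uniformly bounded logarithms of moduli. For fixed $k$ they are also bounded in $H^1$. So their limits are regular.

Along a convergent sequence, $\Phi_n$ converges in $L^2_{loc}$ by Proposition 3. Apply Proposition 5 successively to $\Phi_n$, $\tilde\Psi_n$ and $\tilde\Lambda_n$, using (4.2) to obtain convergence in $L^2$ at each step. ∎

For $h>0$ put $\varepsilon=-h^{1/3}$, $\zeta=e^{2\pi i/3}$, $\varepsilon_l=\varepsilon\zeta^l$ and
$$\mathbf T_h=T_{1/\varepsilon_2}T_{1/\varepsilon_1}T_{1/\varepsilon_0}.$$
For zero potential this acts on solutions as $\prod(1-\varepsilon_l\partial)=1+h\partial^3$.

Call $h$ admissible if all three numbers $1/\varepsilon_l$ are. By the choice of $\rho$, the inadmissible points of any ray have upper density at most $1/4$. So there are arbitrarily small admissible $h$.

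**Proposition 9.** *Let smooth framed tori $\mathbf x_n$ converge to a point $\mathbf x$ in the domain of $I$, and let $h_n\to0$ be admissible. Then*
$$I(\mathbf T_{h_n}\mathbf x_n)-I(\mathbf x_n)=h_n\dot I(\mathbf x)+o(h_n).$$

*Proof of Proposition 9.* We omit $n$ and number the four successive tori $0,1,2,3$. Let $P_l=1+p_l$ and $Q_l=1+q_l$ belong to the step from $l$ to $l+1$. These functions are uniformly bounded and satisfy (4.3). Summing (4.1), we get
$$F_3-F_0=-\Psi_3^{-1}S\Lambda_0,\qquad S=P_2P_1\varepsilon_0+P_2\varepsilon_1Q_0+\varepsilon_2Q_1Q_0 .$$

Since $\sum\varepsilon_l=0$, we have $S=O(\varepsilon^2)$ in $L^2$, and $\sum p_l$ and $\sum q_l$ are $o(\varepsilon)$. A product of two or three of the $p_l,q_l$ is also $o(\varepsilon)$ in $L^2$, because one factor divided by $\varepsilon$ converges in $L^2$, while the others are bounded and tend to zero in measure. So $P_2P_1P_0-1$ and $Q_2Q_1Q_0-1$ are $o(\varepsilon)$.

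Consequently, in $L^2$,
$$F_3-F_0=O(\varepsilon^2),\qquad\nabla(F_3-F_0)=o(\varepsilon),\qquad\Psi_3^{-1}-\Psi_0^{-1}=o(\varepsilon).$$
Apply Stokes' formula to the linear homotopy from $F_0$ to $F_3$. By these estimates,
$$I(F_3)-I(F_0)=-\operatorname{Re}\int g\,S^j\,dx\,dy+o(\varepsilon^3),\tag{4.4}$$
where $S=S^c+S^jj$ and $g$ belongs to the torus $0$. The functions $g$ are bounded and converge in $H^1$.

The part of $S$ which is linear in $p_l,q_l$ is $p_1\varepsilon_0-p_2\varepsilon_2-\varepsilon_0q_0+\varepsilon_2q_1$. By (4.2), its contribution to $S^j$ is exactly
$$\varepsilon^2\big[\zeta^2(u_3-u_2)-\zeta^2(v_2-v_1)-(w_1-w_0)\big].\tag{4.5}$$
Differentiating $\Psi_{l+1}=P_l\Psi_l$, we find
$$\alpha_{l+1}-\alpha_l=dp_l+p_l\alpha_l-\alpha_{l+1}p_l .$$
By (4.3) and $d\alpha=\alpha\wedge\alpha$, the quotient of this expression by $\varepsilon$ converges in $H^{-1}+L^1$ to minus the derivative of $\alpha$ in the direction $\zeta^l$. The same holds for $\alpha'$. So, after pairing with $g$ and up to $o(\varepsilon^3)$, the expression (4.5) equals
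$$\varepsilon^3\big[w_z-u_{\bar z}+(w_{\bar z}+v_z)+\zeta(v_{\bar z}-u_z)\big].\tag{4.6}$$

Up to $o(\varepsilon^3)$ in $L^1$, the quadratic part of $S$ is
$$\varepsilon^3\big[\alpha(\zeta^2)\alpha(\zeta)+\alpha(\zeta^2)\,\zeta\,\alpha'(1)+\zeta^2\alpha'(\zeta)\alpha'(1)\big].$$
The coefficients of $j$ in the three products are
$$\beta(v+\zeta u)+\bar\beta(u+\zeta v),\qquad\beta(w-v)+\bar\beta'(u+\zeta v),\qquad\beta'(w-v)+\bar\beta'(w-\zeta v).$$
Their total contribution is
$$\varepsilon^3\big[\theta w+\bar\theta u+(\bar\beta'w-\beta'v)+\zeta(\beta u+\bar\beta v)\big].\tag{4.7}$$

The terms in parentheses in (4.6) and (4.7) cancel, by the second equation (2.5) for $\Lambda$ and for $\Psi$. What remains is $\varepsilon^3\sigma=-h\sigma$. Substitution into (4.4) completes the proof. ∎

### 4.2. Construction of the flow

In the rest of this section, distances and limits are taken modulo equivalence.

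Every framed torus $\mathbf x$ has a neighbourhood in which the potentials $u$ and $v$ lie in a class $\mathcal B$. In a bounded neighbourhood of this kind the following compactness property holds.

(C) *A sequence of smooth framed tori whose potentials $u$ inherit the spectra of a strongly convergent sequence has a convergent subsequence.*

Indeed, a subsequence of the potentials converges by Proposition 4. The frames have regular weak limits. Proposition 5 applies first to $\Psi$ and then to $\Lambda$.

**Proposition 10.** *Let smooth framed tori $\mathbf x_n$ converge to $\mathbf x$, and let $h_n\to0$ be admissible. Suppose that $\mathbf y_n$ is obtained from $\mathbf x_n$ in one of the following ways:*

*(a) by a motion for a time $t_n\to0$;*

*(b) by $N_n$ applications of $\mathbf T_{h_n}$, where $N_nh_n\to0$;*

*(c) by $N_n$ repetitions of a motion for time $-h_n$ followed by $\mathbf T_{h_n}$, where $N_nh_n$ is bounded.*

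*Then $\mathbf y_n\to\mathbf x$. In case (b) all the iterates are defined for large $n$.*

*Proof of Proposition 10.* Fix a small $\delta>0$. Follow each chain until it ends or its distance from $\mathbf x$ first becomes at least $\delta$. All its members inherit the spectrum of $\mathbf x_n$. By (C) and Proposition 8, for large $n$ every application of $\mathbf T_{h_n}$ in the stopped chains is defined, and it moves the torus by $o(1)$ uniformly. It is enough to show that the distance $\delta$ is not reached for large $n$. If it is reached, a subsequence of the endpoints converges to some $\mathbf y$ at distance $\delta$ from $\mathbf x$.

We use the functionals $I$ attached to $\mathbf x$, keeping $\|F'-F\|_\infty\le3\delta$ along the chain by translations. Whenever this norm reaches $2\delta$, some translate of $F'$ is within $\delta+o(1)$ of $F$. The translation vector changes $F$ by at most $5\delta$, so it is close to a period of $F$. After subtracting this period, the vector is small and the translation does not change $I$.

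By (C), $\dot I$ is bounded along the stopped chains, and the error in Proposition 9 is $o(h_n)$ uniformly along them. In cases (a) and (b), Propositions 7 and 9 show that the total change of $I$ tends to zero. Thus $I(\mathbf y)=I(\mathbf x)$ for all $I$, contrary to Proposition 7.

In case (c), property (C) and case (a) show that $\dot I$ varies by $o(1)$ during each motion, uniformly. The motion changes $I$ by $-h_n\dot I+o(h_n)$. The following map $\mathbf T_{h_n}$ changes it by $h_n\dot I+o(h_n)$. The total change is $N_n\,o(h_n)\to0$, and we reach the same contradiction. ∎

Let $\mathcal T$ be the space of tori in $S^3$, that is, of Möbius images of the $W^{2,2}$ tori in $\mathbb R^3$, taken modulo translations of $z$. In each stereographic chart it has the topology of Section 3.2.

**Theorem 1.** *There is a unique maximal continuous local flow $S_t$ on $\mathcal T$ whose orbits through smooth tori are, locally in time and in any stereographic chart, their mNV deformations. It has the following properties.*

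*1) Each $F\in\mathcal T$ has an open existence interval $J(F)\ni0$. If $F_n\to F$, then every compact subinterval of $J(F)$ lies in $J(F_n)$ for large $n$, and $S_tF_n\to S_tF$ uniformly on it.*

*2) The flow preserves the conformal class and the Willmore functional, and it commutes with Möbius transformations.*

*3) A smooth torus remains smooth throughout $J(F)$.*

*Proof of Theorem 1.* Fix a torus $\mathbf x$ in $\mathbb R^3$. We treat $t\ge0$, since the substitution $z\to-z$ reverses time.

Take a neighbourhood $\mathcal U$ of $\mathbf x$ on whose closure (C) and Proposition 8, 2) apply. By Proposition 10 (a), (b) and Proposition 8, 1), there are $\tau>0$ and a neighbourhood $\mathcal V$ with the following property. If $\mathbf y(s)$ is a motion starting in $\mathcal V$ and $h$ is small and admissible, then the tori
$$\mathbf T_h^l\,\mathbf y(s),\qquad 0\le s\le\tau,\quad 0\le lh\le\tau,\tag{4.8}$$
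are defined and lie in $\mathcal U$, together with the intermediate Darboux transforms.

In particular, the mNV deformation of a smooth torus from $\mathcal V$ stays in $\mathcal U$ up to time $\tau$, for as long as it exists. Its potential $U$ lies in $\mathcal B$ and keeps its spectrum. By Proposition 4 it is bounded in $H^3$. Also $\min|\lambda|/\max|\lambda|$ is bounded below. By Proposition 6 the deformation exists on all of $[0,\tau]$.

Let $\mathbf x'\in\mathcal V$ be any torus in $\mathbb R^3$. Take smooth tori $\mathbf x_n\to\mathbf x'$, any motions $\mathbf x_n(s)$ starting at them, and $t\in[0,\tau]$. By (C), every subsequence of $\mathbf x_n(t)$ has a further subsequence which converges. Let $\mathbf y$ be such a limit.

Choose $h_i\to0$ admissible for the lattice of $\mathbf x'$, and put $N_i=\lfloor t/h_i\rfloor$. By Proposition 8, 2), the limit
$$\mathbf y_i=\lim_{n\to\infty}\mathbf T_{h_i}^{N_i}\mathbf x_n$$
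exists and does not depend on the approximating sequence. Choose $n_i\to\infty$ in our subsequence so that $\mathbf T_{h_i}^{N_i}\mathbf x_{n_i}$ is within $1/i$ of $\mathbf y_i$. By Proposition 10 (a), $\mathbf x_{n_i}(N_ih_i)\to\mathbf y$.

For each $l$ the family (4.8) is a motion in $s$. Hence the tori
$$\mathbf T_{h_i}^l\,\mathbf x_{n_i}\big((N_i-l)h_i\big),\qquad l=0,\dots,N_i,$$
form a chain of type (c). Its last member therefore tends to $\mathbf y$ as well. Thus $\mathbf y=\lim\mathbf y_i$ depends only on $\mathbf x'$ and $t$. So the whole sequence $\mathbf x_n(t)$ converges, and we call its limit $S_t\mathbf x'$. It lies in $\mathbb R^3$, because the mNV deformations do.

Proposition 10 (a) gives $\mathbf x_n(t_n)\to S_t\mathbf x'$ whenever $t_n\to t$. By density of smooth tori, $S_t\mathbf x'$ is jointly continuous in $t$ and $\mathbf x'$.

Taking a constant sequence $\mathbf x_n$, we see that a motion is determined, up to equivalence, by its initial torus. This gives the group law and Möbius equivariance for smooth tori, and then for all tori by continuity. Density also shows that the local constructions agree on overlaps and are unique. They define a maximal local flow with property 1).

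The lattice does not change. The functional $W$ is continuous, and it is constant along smooth deformations by Propositions 1 and 4. This proves 2). Finally, near each point of an orbit, smooth tori remain smooth for a uniform time in both directions. So the set of times at which the orbit is smooth is open and closed in $J(F)$. ∎

Passing to the limit in Proposition 7 shows that every orbit satisfies $dI/dt=\dot I$ locally in time. In this weak sense the nonsmooth tori move with the mNV normal velocity.

## 5. Willmore functional and global existence

We need three further known results.

(i) *Weak compactness* [KL, Theorems 3.1 and 4.1, and the proof of Proposition 4.1]. Let $F_n$ be tori with convergent lattices and bounded $W$. After Möbius transformations and passage to a subsequence, they converge weakly in $W^{2,2}_{loc}$ off a finite set $\mathcal S$, and $\log|\partial_xF_n|$ is locally uniformly bounded there. Near each point $p$ the limit $F$ satisfies
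$$\log|F_x|=m_p\log|z-p|+\varphi ,$$
where $m_p\ge0$ is an integer, $\varphi$ is bounded and $\Delta\varphi\in L^1$. If all $m_p$ vanish, $F$ is a torus in our sense. The Li–Yau inequality gives $W(F)\ge4\pi(m_p+1)$.

(ii) *The Brezis–Merle inequality* [BM]. Suppose that periodic functions $\varphi_n$ have bounded means and $\frac12\Delta\varphi_n\ge-f_n$, where $f_n\ge0$ converge as measures. Then $\varphi_n$ is bounded in $L^1$. Moreover, $e^{\varphi_n}$ is bounded in $L^q$ near every point at which the limit measure has mass less than $2\pi/q$.

(iii) *Regularity* [S2, Section 2]. A solution of the Dirac equation with an $L^2$ potential which belongs to $L^q$ for some $q>2$ belongs locally to every $L^s$, $s<\infty$. An isolated singularity of such a solution is removable, as one sees by cutting off a small disc.

**Proposition 11.** *Let $F_n$ be smooth tori with convergent lattices, whose potentials $u$ inherit the spectra of a sequence $u_n^0\to u^0$ in $L^2$. Assume that either $\lim W(F_n)<12\pi$ or, for some $r>0$,*
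$$\limsup_n\ \sup_{z_0}\int_{|z-z_0|<r}(H^2-K)\,d\mu<4\pi .$$
*Then, after Möbius transformations, a subsequence converges to a torus in $\mathbb R^3$.*

*Proof of Proposition 11.* Apply (i). We may assume that $\lambda_n\to\lambda$ in $L^2_{loc}$ off $\mathcal S$, that $U_n\rightharpoonup U$, and that $\log|\lambda_n|\to\log|\lambda|$ in $L^1$. We may also assume that $U_n^2$ and $|w_n|^2$ converge as measures. Let $\nu_p$ and $\nu'_p$ be the masses of these two limits at $p$. By (2.5),
$$\nu'_p-\nu_p=\pi m_p/2 .$$
Under the first hypothesis $W(F)+4\nu_p<12\pi$, so $m_p\le1$ and $\nu_p<2\pi$. Under the second $\nu'_p<\pi$, and again $m_p\le1$.

The case $m_p=1$ is impossible. In that case $(z-p)^{-1}\lambda$ would be a single-valued solution with a potential of modulus $|U|$. Its modulus would be comparable to $|z-p|^{-1/2}$, so it would lie in $L^3$ but not in $L^4$, contrary to (iii).

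Hence $F$ is a torus, $\lambda$ is regular, and $\nu_p'<2\pi$ for all $p$. It remains to prove that no energy is lost.

By Proposition 2, $U_n$ inherits the spectrum of $u_n^0$. So, for every large admissible $k$ outside a countable set, $U_n$ has a Floquet function $\Phi_n$ with exponents $(k,a(k;u_n^0))$. As in (2.6), write
$$d(\lambda_n^{-1}\Phi_n)=\lambda_n^{-1}dz\,\Phi'_n .\tag{5.1}$$
Here $\Phi_n'$ is a Floquet function with potential $-w_n$. It is nonzero because $\Phi_n$ is unbounded. Normalize it so that the periodic part of $\log|\Phi'_n|$ has zero mean.

By (3.1), (ii) and the inequality $\nu'_p<2\pi$, the functions $\Phi'_n$ are bounded in $L^q_{loc}(\mathbb C)$ for some $q\in(1,2)$. Let $\Phi'$ be a weak limit. On a disc carrying little energy, $\Phi_n'$ is bounded in $L^4$, hence in $W^{1,4/3}$, and a subsequence converges almost everywhere. Since $\log|\Phi'_n|$ is bounded in $L^1$, we have $\Phi'\ne0$.

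By (5.1), the gradients of $\lambda_n^{-1}\Phi_n$ are bounded in $L^q_{loc}$ off $\mathcal S$. Along some period these functions have multipliers bounded away from $1$. The Poincaré inequality therefore bounds them in $W^{1,q}_{loc}$ off $\mathcal S$. Thus a subsequence of $\Phi_n$ converges there in $L^2_{loc}$ to a solution of $D_U\Phi=0$, and
$$d(\lambda^{-1}\Phi)=\lambda^{-1}dz\,\Phi' .$$
The right side is nonzero and lies in $L^q$ across $\mathcal S$. By the Sobolev inequality, $\Phi\in L^{2q/(2-q)}_{loc}(\mathbb C)$, and this exponent exceeds $2$. By (iii), $\Phi$ is a Floquet function of $U$ with exponents $(k,a(k;u^0))$.

It follows that $a(k;U)=a(k;u^0)$ for all large admissible $k$. Proposition 4 gives $\|U\|=\|u^0\|=\lim\|U_n\|$, so $U_n\to U$ strongly. By (ii), $\lambda_n$ is now bounded in $L^4$, and hence it converges in $L^2$ on the whole torus. Proposition 5 completes the proof. ∎

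**Theorem 2.** *Let $F\in\mathcal T$.*

*1) If $W(F)<12\pi$, then $J(F)=\mathbb R$, and the orbit of $F$ is precompact in $\mathcal T$ modulo Möbius transformations.*

*2) For any value of $W(F)$, if $t_*$ is a finite endpoint of $J(F)$, then for every $r>0$ the tori $S_tF$ satisfy*
$$\limsup_{t\to t_*}\ \sup_{z_0}\int_{|z-z_0|<r}(H^2-K)\,d\mu\ge4\pi .$$

*Proof of Theorem 2.* In case 1), let $t_i\in J(F)$ be any sequence. In case 2), suppose that the inequality fails, and let $t_i\to t_*$. Take smooth tori $F_n\to F$. By Theorem 1, if $n_i$ grows fast enough, the tori $S_{t_i}F_{n_i}$ satisfy the hypotheses of Proposition 11. So, along a subsequence, $g_iS_{t_i}F_{n_i}$ converges to a torus in $\mathbb R^3$ for some Möbius transformations $g_i$.

We can choose $n_i$ in advance so that $g_iS_{t_i}F$ has the same limit. Fix $i$, and consider all $g$ such that, for some $n$, the torus $F'=gS_{t_i}F_n$ satisfies
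$$|F'|+\big|\log|F'_x|\big|\le i .$$
These $g$ form a precompact set, because a divergent sequence of Möbius transformations has a subsequence which tends to a constant off one point. Hence, for large $n_i$, the tori $gS_{t_i}F_{n_i}$ and $gS_{t_i}F$ are within $1/i$ of each other for all such $g$. For large $i$, the transformation $g_i$ is one of them.

Thus $g_iS_{t_i}F$ converges. By Theorem 1, the tori $S_{t_i}F$ can then be deformed in both directions for a time independent of $i$. This excludes a finite endpoint in both cases, and it proves the precompactness in 1). ∎

Three points are not settled here. We do not continue the flow past a singularity when $W\ge12\pi$. Uniqueness is proved among limits of smooth deformations, and not among all weak solutions. Finally, the flow is constructed modulo translations of $z$. These do not affect the surface, and they correspond to adding a function of $t$ to $V$.

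**Question.** *Under the normalization $\int V=0$, does the conformal parametrization itself depend continuously on the initial $W^{2,2}$ torus?*
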